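# Multi-solitons of the spin Benjamin–Ono equation and soliton resolution for all $L^2$ data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berntson, Langmann and Lenells constructed multi-solitons of the spin Benjamin–Ono equation, valid while their poles avoid each other and the real axis. We classify these solutions and continue them through all collisions, on the line and on the circle. On the line we give a closed formula for them and characterize them spectrally, as conjectured by Gérard. We then prove that the flow extends continuously to $L^2(\mathbb R)$ and that every $L^2$ solution resolves into solitons and radiation. No decay assumption is needed. The radiation is a free wave multiplied by an explicit unitary factor, which cannot be omitted in general.

## 1. Introduction

Written for the transpose of the unknown in [BLL], the spin Benjamin–Ono equation is
$$U_t=\partial_x(|D|U-U^2)-i[U,|D|U],\qquad D=-i\partial_x. \tag{1.1}$$
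Throughout, $U$ takes values in Hermitian $d\times d$ matrices, and $x\in\mathbb R$ or $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$. We write $\dagger$ for the matrix adjoint and $\|\cdot\|$ for the $L^2$ norm, using the Hilbert–Schmidt norm on matrices. Let $\Pi$ be the projection onto nonnegative frequencies. The Lax operator is
$$L_Uf=Df-\Pi(Uf)\qquad\text{on }\mathcal H=\Pi L^2(\mathbb C^d).$$

Put $\alpha(z)=1/z$ on $\mathbb R$ and $\alpha(z)=\frac12\cot\frac z2$ on $\mathbb T$. A *pole datum* is a function
$$U(x)=i\sum_{j=1}^NP_j\,\alpha(x-a_j)-i\sum_{j=1}^NP_j^\dagger\,\alpha(x-\bar a_j), \tag{1.2}$$
where the $a_j$ are distinct (mod $2\pi$ on $\mathbb T$), $\operatorname{Im}a_j<0$, each $P_j$ is a rank-one idempotent, and the constant Laurent coefficient of $U$ at $a_j$ preserves $\operatorname{Ran}P_j$. These are the constraints of [BLL, Theorem 3.1], transposed.

### Previous results

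The main theorem of [BLL] says that (1.2) solves (1.1) if it starts from a pole datum and its parameters follow the spin Calogero–Moser system. This holds as long as that system has a solution and $\operatorname{Im}a_j(t)<0$. The constraints are solved there for generic parameters.

Gérard [G1] found the Lax pair and proved global well-posedness, with uniform bounds, in $H^k$ for integers $k\ge2$. He deduced that the poles avoid the real axis as long as they do not collide. He conjectured that collisions are harmless and that multi-solitons have a spectral characterization. I know of no result for $d\geq2$ below $H^2$, or on long-time asymptotics of general solutions.

Much more is known for $d=1$.

- Multi-solitons are described in [M, GK, S1]. Well-posedness holds in $H^s$ for $s>-\frac12$ [KLV].
- Gassot, Gérard and Miller [GGM] proved soliton resolution for sufficiently decaying $H^1$ data. Gassot and Gérard [GG] treated infinite-order multi-solitons, which have no radiation.
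- Pan and Tian [PT1] proved resolution with free radiation when $\langle x\rangle^\beta u_0\in H^s$, $\beta>\frac12$, $s>-\frac12$. See [PT2] for data in $H^s\cap L^1$. The paper [PT1] also excludes positive singular spectrum, without weights.
- For arbitrary $L^2$ data, Badreddine, Killip and Vişan [BKV] found the asymptotics in bounded windows moving at constant speed.

### New results

Let $q=(z-i)/(z+i)$ on $\mathbb R$ and $q=e^{iz}$ on $\mathbb T$. Consider matrix functions $\Theta$ that are rational in $q$, holomorphic for $|q|\le1$ and unitary for $|q|=1$, and whose determinant has $N$ zeros in $|q|<1$. On $\mathbb T$ we also require $\det\Theta\ne0$ at $q=0$. Define
$$\mathcal M_N=\{-i\Theta_x\Theta^{-1}\}.$$
Let $\bar a_1,\dots,\bar a_N$ be the zeros of $\det\Theta$ in the variable $z$, with multiplicity. We call the $a_j$ the *poles* of $U=-i\Theta_x\Theta^{-1}$. Since $\det\Theta$ is a Blaschke product,
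$$\operatorname{tr}U=\sum_{j}i\big(\alpha(x-a_j)-\alpha(x-\bar a_j)\big). \tag{1.3}$$

Call a family $(v_j,x_j,n_j)$ *admissible* if $v_j>0$, $x_j\in\mathbb R$, the $n_j\in\mathbb C^d$ are unit vectors, and $n_j\perp n_k$ whenever $j\ne k$ and $v_j=v_k$. For a family of size $N$, put $V=\operatorname{diag}(v_j)$ and $\mathbf n=(n_1,\dots,n_N)\in\mathbb C^{d\times N}$. Define $M\in\mathbb C^{N\times N}$ by
$$M_{jj}=x_j-\frac i{v_j},\qquad M_{jk}=\frac{-2i\,n_j^\dagger n_k}{v_j-v_k}\quad(v_j\ne v_k),$$
with all other entries zero.

**Theorem 1 (multi-solitons).**

(a) On $\mathbb R$ and $\mathbb T$, the pole data are exactly the elements of $\mathcal M_N$ with distinct poles. Any distinct $a_j$ in the lower half-plane and any lines $\ell_j\subset\mathbb C^d$ determine exactly one pole datum with $\operatorname{Ran}P_j=\ell_j$.

(b) On $\mathbb R$ and $\mathbb T$, a solution starting in $\mathcal M_N$ stays in $\mathcal M_N$ for all $t\in\mathbb R$. Its poles satisfy $-C\le\operatorname{Im}a_j(t)\le-c<0$ uniformly in $t$.

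(c) For $U_0\in L^2(\mathbb R)$ the following are equivalent:

1. $U_0\in\mathcal M_N$.
2. $L_{U_0}$ has exactly $N$ negative eigenvalues $-v_j/2$, with multiplicity, and $\|U_0\|^2=2\pi\sum v_j$.
3. $U_0$ is given by (1.4) at $t=0$ for an admissible family of size $N$.

In that case the solution is
$$U(t,x)=2\,\mathbf n\,(x-M-tV)^{-1}V^{-1}(x-M^\dagger-tV)^{-1}\mathbf n^\dagger. \tag{1.4}$$
Its poles are the eigenvalues of $M+tV$, and $1/\max v_k\le-\operatorname{Im}a_j(t)\le1/\min v_k$.

By uniqueness in $H^2$, the solutions of [BLL] coincide with these. So their half-plane hypothesis and their genericity assumption can both be dropped.

Collisions do occur. For $N=2$, $(v_1,v_2)=(2,1)$, $x_1=x_2=0$ and $|n_1^\dagger n_2|=\frac18$, one finds $(a_1-a_2)^2=t(t+i)$. The Calogero–Moser solution breaks down at $t=0$, while (1.4) stays smooth.

**Theorem 2 (the $L^2$ flow).** On the line, the $H^2$ solution map $(t,U_0)\mapsto U(t)$ extends uniquely to a continuous map $\mathbb R\times L^2\to L^2$.

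**Theorem 3 (soliton resolution).** Let $d\ge1$ and let $U_0\in L^2(\mathbb R)$ be Hermitian. Let $-v_1/2\le-v_2/2\le\cdots$ be the negative eigenvalues of $L_{U_0}$; the list may be empty, finite or infinite. Define the unitary matrix function $G$ by
$$G'=iU_0G,\qquad G(0)=1.$$
Then there are an admissible family $(v_j,x_j,n_j)$ and $g_\pm\in\Pi L^2(\mathbb C^{d\times d})$ such that
$$\|U_0\|^2=2\pi\sum_jv_j+2\|g_\pm\|^2$$
and the following holds. Put $\rho_\pm(t)=G\,e^{itD^2}g_\pm$ and define $r_J^\pm$ by
$$U(t,x)=\sum_{j\le J}\frac{2v_j\,n_jn_j^\dagger}{1+v_j^2(x-x_j-v_jt)^2}+\rho_\pm(t,x)+\rho_\pm(t,x)^\dagger+r_J^\pm(t,x).$$
For every finite $J$,
$$\lim_{t\to\pm\infty}\|r_J^\pm(t)\|^2=2\pi\sum_{j>J}v_j. \tag{1.5}$$
If $U_0\in H^k$ with $k\in\mathbb N$, then also $\limsup_{t\to\pm\infty}\|r_J^\pm(t)\|_{H^k}^2\le C\sum_{j>J}v_j$, with $C$ independent of $J$.

The right side of (1.5) tends to $0$ as $J\to\infty$. The positions $x_j$ and polarizations $n_j$ are the same in both time directions. By Theorem 1(c), the multi-solitons are exactly the solutions with finitely many solitons and no radiation.

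To my knowledge Theorem 3 is new even for $d=1$, since it describes the radiation with no decay hypothesis. Unlike [PT1], it does not cover negative regularity.

**Remark.** The standard $L^2$ asymptotic formula is $e^{itD^2}g=c_\pm|t|^{-1/2}e^{-ix^2/4t}\hat g(-x/2t)+o(1)$. So if $G(\mp\infty)$ exists, for example when $U_0\in L^1\cap L^2$, then $G$ may be replaced in (1.5) by this constant, and the radiation is free.

In general $G$ is needed. Take $d=1$ and $U_0=-(1+x^2)^{-1/2}$. Then $L_{U_0}\ge0$, so there are no solitons and $g_+\neq0$. Here $G=e^{-i\operatorname{arsinh}x}$, and $e^{-itD^2}\Pi U(t)=(4tD)^ig_++o(1)$ has no limit as $t\to+\infty$.

**Sources of the method.** Section 3 adapts Gérard's explicit formula [G2]; see [S2] for matrix versions of such formulas. Identity (4.2) extends Wu's identity [W], in the form used in [GG]. Lemma 7 follows [GGM]. The factor $G$ is a matrix version of Tao's gauge [T]. The main new step is Proposition 9, whose estimates are in the spirit of Kato–Rosenblum trace-class scattering theory.

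## 2. A commutator formula

In Sections 2–5 we work on the line, with $\hat f(\xi)=\int e^{-ix\xi}f\,dx$. Inner products are linear in the first argument, and operators act on matrices column by column. Put $\Pi_-=1-\Pi$, $T_bf=\Pi(bf)$ and $H^m_+=H^m\cap\mathcal H$. For a matrix function $A\in L^2$, put $A^*f=\int A^\dagger f\,dx$.

Let $U\in L^2$, $L=L_U$ and $F=\Pi U$. Then $U=F+F^\dagger$ and $\|U\|^2=2\|F\|^2$. Also $\int Uf=F^*f$ for $f\in\mathcal H$.

The operator $U(D+i)^{-1}$ is Hilbert–Schmidt, with norm $C\|U\|$. Hence $L$ is self-adjoint on $H^1_+$, is bounded below, and has essential spectrum $[0,\infty)$. It depends continuously on $U\in L^2$ in the norm resolvent sense. Let $E$ be its spectral measure.

For $U\in H^{m-1}$ we have $\|Uf\|_{H^{m-1}}\le C\|U\|_{H^{m-1}}\|f\|_{H^{m-1/4}}$. By induction on $m\geq1$,
$$\operatorname{Dom}L^m=H^m_+,\qquad\|f\|_{H^m}\asymp\|L^mf\|+\|f\|, \tag{2.1}$$
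with constants controlled by $\|U\|_{H^{m-1}}$. The same holds for $D-U$ on all of $L^2$.

Let $\mathcal X=\{f\in\mathcal H:\hat f\in H^1(0,\infty)\}$. For $f\in\mathcal X$ define
$$\widehat{Xf}=i\hat f'\ \text{ on }(0,\infty),\qquad If=\hat f(0+).$$
Let $S_\eta f=e^{i\eta x}f$ for $\eta\ge0$. The adjoint semigroup $S_\eta^*f=\Pi(e^{-i\eta x}f)$ has generator $-iX$.

Put $\mathcal C=\mathcal X\cap H^1_+$. This space is dense in $\mathcal H$, and compactly embedded by Rellich's theorem.

Integration by parts in $\xi$ gives, for $f,g\in\mathcal X$, $\operatorname{Im}z>0$ and $b\in L^2\cap L^\infty$,
$$\langle Xf,g\rangle-\langle f,Xg\rangle=-\tfrac i{2\pi}\langle If,Ig\rangle, \tag{2.2}$$
$$\big((X-z)f\big)(z)=\tfrac1{2\pi i}If, \tag{2.3}$$
$$XT_bf=T_bXf+\tfrac i{2\pi}(\Pi b)If,\qquad IT_bf=\textstyle\int bf. \tag{2.4}$$
If also $Df\in\mathcal X$, then $XDf=DXf+if$ and $IDf=0$.

For a smooth function $\psi$, put $\chi(\lambda)=(\psi(\lambda)-\psi(0))/\lambda$. When $\chi'$ is bounded, define $K_\psi$ by
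$$\langle K_\psi f,g\rangle=\sum_{l=1}^d\iint\frac{\chi(\lambda)-\chi(\mu)}{\lambda-\mu}\,d\langle E(\mu)f,F_l\rangle\,d\langle E(\lambda)F_l,g\rangle,$$
where the $F_l$ are the columns of $F$, and the kernel is $\chi'$ on the diagonal. The norm of $K_\psi$ is at most $\|F\|^2\sup|\chi'|$. In this notation a product kernel $a(\lambda)b(\mu)$ gives the operator $a(L)FF^*b(L)$.

**Lemma 4.** Suppose that $\psi\in C_c^\infty$ and $f\in\mathcal X$, or that $\psi(\lambda)=e^{-it\lambda^2}$ and $f\in\mathcal C$. Then $\psi(L)f\in\mathcal C$, and
$$I\psi(L)f=\psi(0)If-F^*\chi(L)f, \tag{2.5}$$
$$X\psi(L)f=\psi(L)Xf+i\psi'(L)f-\tfrac i{2\pi}\chi(L)F\,If+\tfrac i{2\pi}K_\psi f. \tag{2.6}$$
If $\phi\in C_c^\infty$ equals $1$ near $0$ and $f\in\mathcal C$, then $\phi(L/n)f\to f$ in $\mathcal C$.

*Proof.* First let $U\in L^2\cap L^\infty$. By (2.4), $T_U$ is bounded on $\mathcal X$. So $e^{isL}$, like $e^{isD}$, is a $C_0$-group on $\mathcal X$. On the domain of its generator,
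$$IL=-F^*,\qquad[X,L]=i-\tfrac i{2\pi}FI.$$
Integrating, we get for all $f\in\mathcal X$
$$\begin{aligned}Ie^{isL}f&=If-i\int_0^sF^*e^{i\sigma L}f\,d\sigma,\\ Xe^{isL}f&=e^{isL}(X-s)f+\frac1{2\pi}\int_0^se^{i(s-\sigma)L}F\,Ie^{i\sigma L}f\,d\sigma.\end{aligned} \tag{2.7}$$
Substitute the first line into the second. Both right sides are then continuous in $U\in L^2$. Since $X$ is closed, (2.7) holds for every $U\in L^2$.

These are (2.5) and (2.6) for $\psi=e^{is\lambda}$. All terms grow at most polynomially in $s$, so Fourier superposition gives the case $\psi\in C_c^\infty$.

Finally, apply this case to $\psi_n=e^{-it\lambda^2}\phi(\lambda/n)$. The functions $\psi_n$, $\psi_n'/(1+|\lambda|)$, $\chi_n$ and $\chi_n'$ converge pointwise and are uniformly bounded. Dominated convergence gives the remaining claims; the last one is the case $t=0$. ∎

## 3. The flow on $L^2$

From now on $L=L_{U_0}$ and $F=\Pi U_0$.

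**Proposition 5.** Theorem 2 holds. For each $U_0\in L^2$ and $t\in\mathbb R$ there is a unitary operator $\Omega_t$ on $\mathcal H$ with $\Omega_t\mathcal C=\mathcal C$ and
$$\Pi U(t)=\Omega_tF,\qquad L_{U(t)}\Omega_t=\Omega_tL, \tag{3.1}$$
$$X\Omega_t=\Omega_t(X-2tL),\qquad I\Omega_t=I\quad\text{on }\mathcal C. \tag{3.2}$$

By (2.3), the identities (3.2) imply the explicit formula
$$\big(\Omega_t(X-2tL-z)g\big)(z)=\tfrac1{2\pi i}Ig\qquad(g\in\mathcal C,\ \operatorname{Im}z>0). \tag{3.3}$$

*Proof. Step 1: $U_0\in H^2$.* Put $L_t=L_{U(t)}$ and $B=i(T_{|D|U}-T_U^2)$. By [G1, Theorem 1 and the proof of Corollary 1],
$$\partial_tL_t=[B,L_t],\qquad\partial_t\Pi U=\mathcal P\,\Pi U,$$
where
$$\mathcal P=B+iL_t^2=iD^2-2iT_UD-2iT_{D\Pi_-U}.$$
The operator $B$ is skew-adjoint. It is bounded, and norm continuous in $t$, on each of $\mathcal H$, $H^1_+$ and $\mathcal X$.

Solve $\Psi_t'=B\Psi_t$ with $\Psi_0=1$, and put $\Omega_t=\Psi_te^{itL^2}$. Then $\Omega_t$ is unitary and (3.1) holds. Lemma 4 gives $\Omega_t\mathcal C=\mathcal C$.

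By the last claim of Lemma 4, it suffices to check (3.2) on $f=\phi(L)f_0$ with $\phi\in C_c^\infty$ and $f_0\in\mathcal C$. By (2.6), $g=\Omega_tf$ is $C^1$ in $t$ with values in $\mathcal X$, and $g'=\mathcal Pg$. Also $L_tg$ and $L_t^2g$ lie in $\mathcal X$, and hence so do $Dg$ and $D^2g$. Now (2.4) gives
$$I\mathcal Pg=-2i\int D\big((\Pi_-U)g\big)=0,\qquad X\mathcal Pg=\mathcal PXg-2L_tg.$$
Therefore $\partial_tIg=0$ and $\partial_t(\Omega_t^*Xg)=-2Lf$. This proves (3.2).

*Step 2: $U_0\in L^2$.* Let $U_0^n\in H^2$ converge to $U_0$ in $L^2$, and let $t_n\to t$. Write $\Omega^n$ for the corresponding operators at time $t_n$.

By (3.1), $\|U^n(t_n)\|=\|U_0^n\|$. So (2.1), (3.1) and (3.2) show that $\Omega^n$ and $(\Omega^n)^*$ are uniformly bounded on $\mathcal C$. By compactness and density, both converge strongly on $\mathcal H$ along a subsequence. The limit $\Omega$ is therefore unitary, and $\Omega\mathcal C=\mathcal C$.

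Along this subsequence $\Pi U^n(t_n)\to\Omega F$ in $L^2$. The intertwining in (3.1) passes to the limit through resolvents. The identities (3.2) pass to the limit by weak convergence in $\mathcal C$.

The space $(X-z)\mathcal C$ contains every $f\in\mathcal H$ with $\hat f$ compactly supported. Hence $(X-2tL-z)\mathcal C=\Omega^*(X-z)\mathcal C$ is dense, and (3.3) determines $\Omega$ from $(t,U_0)$. So the limit does not depend on the subsequence or on the approximating sequence. This gives the continuous extension. ∎

## 4. The spectrum of $L$

Suppose $L\varphi=\lambda\varphi$ with $\varphi\in\mathcal X$. Differentiating (2.7) at $s=0$ gives $X\varphi\in H^1_+$ and
$$F^*\varphi=-\lambda I\varphi,\qquad(\lambda-L)X\varphi=i\varphi-\tfrac i{2\pi}FI\varphi. \tag{4.1}$$
Pairing with a second such eigenvector $\tilde\varphi$, with eigenvalue $\tilde\lambda$, yields
$$(\lambda-\tilde\lambda)\langle X\varphi,\tilde\varphi\rangle=i\langle\varphi,\tilde\varphi\rangle+\tfrac{i\tilde\lambda}{2\pi}\langle I\varphi,I\tilde\varphi\rangle. \tag{4.2}$$

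Let $\lambda=-v/2<0$ be an eigenvalue. Its spectral projection has finite rank and equals $\psi(L)$ for some $\psi\in C_c^\infty$. By Lemma 4 and the density of $\mathcal X$, the eigenspace lies in $\mathcal C$.

By (4.2), $\sqrt{v/4\pi}\,I$ is an isometry from this eigenspace into $\mathbb C^d$. By (2.2), the compression of $X$ to the eigenspace is a self-adjoint operator minus $i/v$.

Diagonalize these compressions. We obtain an orthonormal basis $(\varphi_j)$ of the negative spectral subspace and an admissible family $(v_j,x_j,n_j)$. With $\lambda_j=-v_j/2$ and $p_j=x_j-i/v_j$, they satisfy
$$L\varphi_j=\lambda_j\varphi_j,\qquad I\varphi_j=\sqrt{4\pi/v_j}\;n_j,\qquad(X-p_j)\varphi_j\perp\ker(L-\lambda_j). \tag{4.3}$$
By (4.1), $F^*\varphi_j=\sqrt{\pi v_j}\,n_j$.

If $L\varphi=0$, then $\xi\hat\varphi(\xi)=\widehat{U_0\varphi}(\xi)$ for $\xi>0$. The right side is continuous and $\hat\varphi\in L^2$, so it vanishes at $\xi=0$. Thus $F^*\varphi=0$.

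**Lemma 6.** The spectrum of $L$ in $(0,\infty)$ is purely absolutely continuous.

For $d=1$ this is proved in [PT1] by resolvent estimates. We use a positive commutator instead.

*Proof.* Otherwise there is a unit vector $f=E(\Sigma)f$, where $\Sigma\subset(a,b)$ is a compact null set and $a>0$.

Cover $\Sigma$ by finitely many disjoint intervals $\Delta_k\subset(a,b)$ of total length $\sigma$, which can be arbitrarily small. Normalize the nonzero vectors $E(\Delta_k)f$ to get an orthonormal family $(e_k)$. Choose $\mu_k\in\Delta_k$ and put $r_k=(L-\mu_k)e_k$. Then
$$\sum_k\|r_k\|\le\sigma,\qquad|f(x)|^2\le\sum_k|e_k(x)|^2. \tag{4.4}$$

Put $\Gamma_\xi h=\widehat{U_0h}(\xi)$. The operators $\Gamma_\xi:\mathcal H\to\mathbb C^d$ are bounded and continuous in $\xi$ in the Hilbert–Schmidt norm. Below, inverses are taken on $\operatorname{Ran}E((a,b))$. For $e$ in this space,
$$\hat e(\xi)=\xi\,\widehat{L^{-1}e}(\xi)-\Gamma_\xi L^{-1}e\qquad(\xi>0).$$
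Iterating gives a geometric series whose remainder tends to $0$ in $L^2(0,a/2)$. Hence
$$\hat e(\xi)=-\Gamma_\xi(L-\xi)^{-1}e\qquad(0<\xi<a/2).$$
The definition of $L$ also gives
$$\langle S_\eta e,Le\rangle-\langle S_\eta Le,e\rangle=\eta\langle S_\eta e,e\rangle-\langle e^{i\eta x}\Pi_-(U_0e),e\rangle.$$
So for $0<\eta<\delta<a/2$,
$$\langle S_\eta e_k,r_k\rangle-\langle S_\eta r_k,e_k\rangle=\eta\langle S_\eta e_k,e_k\rangle+\frac1{2\pi}\int_0^\eta\langle\Gamma_{\xi-\eta}e_k,\Gamma_\xi(L-\xi)^{-1}e_k\rangle\,d\xi.$$

Sum over $k$. By Hilbert–Schmidt continuity, the summed integrand differs from $\sum_k\langle\Gamma_0e_k,\Gamma_0L^{-1}e_k\rangle$ by at most $\varepsilon(\delta)$. Here $\varepsilon(\delta)\to0$ as $\delta\to0$, independently of the cover. Since $L^{-1}e_k=\mu_k^{-1}(e_k-L^{-1}r_k)$ and $\mu_k>a$, the last sum has real part at least $-C\sigma$. Taking real parts and dividing by $\eta$ gives
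$$\sum_k\int\cos(\eta x)|e_k|^2dx\le\sum_k\operatorname{Re}\Big\langle2i\frac{\sin\eta x}\eta e_k,r_k\Big\rangle+C\sigma+\varepsilon(\delta).$$

Integrate against $\frac2\delta(1-\frac\eta\delta)\,d\eta$ over $(\eta_0,\delta)$, and let $\eta_0\to0$. Because the sine integral is bounded, the integral of $\eta^{-1}\sin\eta x$ against this weight is $O(1/\delta)$, uniformly in $x$ and $\eta_0$. With (4.4) we obtain
$$\int\Big(\frac{\sin(\delta x/2)}{\delta x/2}\Big)^2|f|^2dx\le C\sigma/\delta+C\sigma+\varepsilon(\delta).$$
Letting $\sigma\to0$ and then $\delta\to0$ gives $1\le0$, a contradiction. ∎

Thus $\mathcal H$ is the orthogonal sum of the closed span of the eigenvectors and $\mathcal H_{ac}=\operatorname{Ran}E((0,\infty))$. Writing $F_{ac}=E((0,\infty))F$, we have
$$F=\sum_j\sqrt{\pi v_j}\,\varphi_jn_j^\dagger+F_{ac},\qquad\|U_0\|^2=2\pi\sum_jv_j+2\|F_{ac}\|^2. \tag{4.5}$$

## 5. Proof of Theorem 3

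### Solitons

**Lemma 7.** As $|t|\to\infty$,
$$(\Omega_t\varphi_j)(x+v_jt)\to\frac{i\,n_j}{\sqrt{\pi v_j}\,(x-p_j)}\quad\text{in }L^2.$$

*Proof.* Fix $z$ with $\operatorname{Im}z>0$. The maps $\Lambda_tf=(\Omega_tf)(z+v_jt)$ are uniformly bounded on $\mathcal H$. By (3.3),
$$\Lambda_t\big(X-z-2t(L-\lambda_j)\big)g=\tfrac1{2\pi i}Ig\qquad(g\in\mathcal C).$$
Dividing by $t$ shows that $\Lambda_t\to0$ on $(L-\lambda_j)\mathcal C$. The same then holds on its closure $\ker(L-\lambda_j)^\perp$.

Taking $g=\varphi_j$ and using (4.3) gives $(p_j-z)\Lambda_t\varphi_j\to I\varphi_j/2\pi i$. This is the claimed limit at every point of the upper half-plane, so the convergence holds weakly. The limit has norm $1$, so the convergence is strong. ∎

### Radiation

**Lemma 8.** There are isometries $W_\pm:\mathcal H_{ac}\to\mathcal H$, intertwining $L^2$ and $D^2$, such that
$$\|e^{itL^2}f-Ge^{itD^2}W_\pm f\|\to0\qquad(t\to\pm\infty).$$

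*Proof.* We use Pearson's theorem [RS, Theorem XI.7]. It states that if $A_1,A_2$ are self-adjoint, $\mathcal J$ is bounded and $A_1\mathcal J-\mathcal JA_2$ is trace class, then $e^{-itA_1}\mathcal Je^{itA_2}$ converges strongly on the absolutely continuous subspace of $A_2$ as $t\to\pm\infty$.

Let $\mathcal D=D-U_0=GDG^{-1}$ on $L^2(\mathbb R;\mathbb C^d)$, and extend $L$ by zero on $\mathcal H^\perp$. Let $\phi\in C_c^\infty(0,\infty)$. The operator $\phi(\mathcal D)-\phi(D)$ has kernel
$$\check\phi(x-y)\big(G(x)G(y)^{-1}-1\big).$$
It is Hilbert–Schmidt, because $\|G(\cdot+r)-G\|\le|r|\,\|U_0\|$. Since $\phi(D)\Pi_-=0$, the operator $\phi(\mathcal D)\Pi_-$ is Hilbert–Schmidt. So is $U_0\phi(L)$.

Put $\mathcal J=\phi(\mathcal D)\phi(L)$ and $\phi_1(\lambda)=\lambda\phi(\lambda)$. On $H^1_+$ we have $\mathcal D-L=-\Pi_-U_0$. Therefore
$$\mathcal D^2\mathcal J-\mathcal JL^2=-\phi_1(\mathcal D)\Pi_-U_0\phi(L)-\phi(\mathcal D)\Pi_-U_0\phi_1(L),$$
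which is trace class.

On $\mathcal H$ the resolvents of $\mathcal D$ and $L$ differ by a compact operator, and hence so do $\phi(\mathcal D)$ and $\phi(L)$. If $f=\phi(L)f$, then $e^{itL^2}f\rightharpoonup0$, so $(\mathcal J-1)e^{itL^2}f\to0$.

It follows that $e^{-it\mathcal D^2}e^{itL^2}f$ converges. The limit lies in the positive spectral subspace of $\mathcal D$, which is $G\mathcal H$; call it $GW_\pm f$. Such $f$ are dense in $\mathcal H_{ac}$. Shifting $t$ gives the intertwining. ∎

The next statement compares the nonlinear evolution with the linear group generated by the square of the *initial* Lax operator.

**Proposition 9.** For $f\in\mathcal H_{ac}$, $\|\Omega_tf-e^{itL^2}f\|\to0$ as $|t|\to\infty$.

*Proof.* Let $\psi(\lambda)=e^{-it\lambda^2}$ and $\Psi=\Omega_t\psi(L)$. For $\hat g\in C_c^\infty(0,\infty)$, put
$$w=Ge^{itD^2}g,\qquad h=\Pi w\in\mathcal C.$$
Since $\Psi$ is unitary, Lemma 8 and density reduce the proposition to showing $\Psi h-h\to0$. For this it suffices to prove
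$$\|h\|^2-\langle\Psi h,h\rangle\to0. \tag{5.1}$$
The dispersive estimate gives $\|w\|_\infty\le C|t|^{-1/2}$. Nonstationary phase gives $|t|^{1/2}w(x)\to0$ for each $x$.

*Step 1: an exact identity.* We have $i\psi'=2t\lambda\psi$. So Lemma 4 and (3.2) give, on $\mathcal C$,
$$X\Psi=\Psi X-\tfrac i{2\pi}\Omega_t\chi(L)FI+\tfrac i{2\pi}\Omega_tK_\psi,\qquad I\Psi=I-F^*\chi(L).$$
Let $h_\eta=S_\eta^*h\in\mathcal C$. Then $\partial_\eta h_\eta=-iXh_\eta$ and $Ih_\eta=\hat h(\eta)$, and $h_\eta\to0$ as $\eta\to\infty$. Differentiate $\langle\Psi h_\eta,h_\eta\rangle$ in $\eta$, use (2.2), and integrate. This gives
$$\begin{aligned}\|h\|^2-\langle\Psi h,h\rangle=\frac1{2\pi}\int_0^\infty\Big[&\langle F^*\chi(L)h_\eta,\hat h(\eta)\rangle+\langle\Omega_t\chi(L)F\,\hat h(\eta),h_\eta\rangle\\&-\langle\Omega_tK_\psi h_\eta,h_\eta\rangle\Big]d\eta.\end{aligned} \tag{5.2}$$
If the columns of $A$ lie in $\mathcal H$, then $A^*h_\eta=\widehat{A^\dagger w}(\eta)$. By Plancherel's theorem,
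$$\Big(\frac1{2\pi}\int_0^\infty|A^*h_\eta|^2d\eta\Big)^{1/2}=\|\Pi(A^\dagger w)\|\le C|t|^{-1/2}\|A\|. \tag{5.3}$$
So the first two terms in (5.2) contribute at most $C|t|^{-1/2}\|\chi(L)F\|$. This tends to $0$, because $|t|^{-1/2}(e^{-it\lambda^2}-1)/\lambda$ is uniformly bounded and tends to $0$ for each $\lambda$.

*Step 2: separating variables in $K_\psi$.* Put
$$\kappa(\lambda,\mu)=\frac{\psi(\lambda)-\psi(\mu)}{\lambda^2-\mu^2}=-it\int_0^1e^{-i(1-\theta)t\lambda^2}e^{-i\theta t\mu^2}d\theta.$$
Direct algebra gives
$$\frac{\chi(\lambda)-\chi(\mu)}{\lambda-\mu}=\kappa(\lambda,\mu)+\frac{\lambda\mu}{\lambda^2+\mu^2}\big(2\kappa(\lambda,\mu)-\kappa(\lambda,0)-\kappa(0,\mu)\big).$$
The Fourier transform of $1/\cosh$ gives
$$\frac{\lambda\mu}{\lambda^2+\mu^2}=\operatorname{sgn}\lambda\,\operatorname{sgn}\mu\int_{\mathbb R}\frac{|\lambda|^{i\gamma}|\mu|^{-i\gamma}}{4\cosh(\pi\gamma/2)}\,d\gamma,$$
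with both sides read as $0$ when $\lambda\mu=0$. Thus the kernel of $K_\psi$ has the form
$$t\int a_{\omega,t}(\lambda)\,e^{-i\theta_\omega t\mu^2}\,\overline{c_\omega(\mu)}\,d\nu(\omega).$$
Here $\nu$ is a finite positive measure, $|a_{\omega,t}|\le1$, $|c_\omega|\le1$ and $0\le\theta_\omega<1$. Only $a_{\omega,t}$ depends on $t$.

By Cauchy–Schwarz in $\eta$ and (5.3), the last term in (5.2) contributes at most
$$C\int|t|^{1/2}\,\big\|\Pi\big((e^{i\theta_\omega tL^2}c_\omega(L)F)^\dagger w\big)\big\|\,d\nu(\omega).$$
The integrand is bounded, by (5.3). By dominated convergence, it remains to prove that for each $u\in\mathcal H$ and $0\le\theta<1$,
$$|t|^{1/2}\big\|\Pi\big((e^{i\theta tL^2}u)^\dagger w\big)\big\|\to0. \tag{5.4}$$

*Step 3: proof of (5.4).* The left side is at most $C\|u\|$. So it suffices to treat eigenvectors and vectors in $\mathcal H_{ac}$.

If $u$ is an eigenvector, or if $\theta=0$, the left side is at most $\|\,|u|\,|t|^{1/2}|w|\,\|$. This tends to $0$ by dominated convergence.

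Now let $u\in\mathcal H_{ac}$ and $\theta>0$. By Lemma 8 and density, we may replace $e^{i\theta tL^2}u$ by $Ge^{i\theta tD^2}g_1$ with $\hat g_1\in C_c^\infty(0,\infty)$. The two factors $G$ cancel, leaving
$$\Pi\big((e^{i\theta tD^2}g_1)^\dagger\,e^{itD^2}g\big).$$
Since $\theta<1$, any two positive numbers $\xi_1,\xi$ satisfy $\xi_1>\xi$ or $\theta\xi_1<\xi$. By finite partitions of unity, we may assume that one of these inequalities holds throughout $\operatorname{supp}\hat g_1\times\operatorname{supp}\hat g$.

In the first case the product has only negative frequencies, so $\Pi$ annihilates it.

In the second case, the first wave is concentrated where $-x/2t\in\theta\operatorname{supp}\hat g_1$, and the second where $-x/2t\in\operatorname{supp}\hat g$. These compact sets are disjoint. By nonstationary phase, the product is $O(|t|^{-m})$ in $L^2$ for every $m$.

This proves (5.4), and hence (5.1). ∎

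### Conclusion

Put $g_\pm=W_\pm F_{ac}$. The mass identity is then (4.5). Apply $\Omega_t$ to the expansion of $F$ in (4.5). Lemmas 7 and 8 and Proposition 9 give, as $t\to\pm\infty$,
$$\Pi U(t)=\sum_{j\le J}\frac{i\,n_jn_j^\dagger}{x-v_jt-p_j}+\rho_\pm(t)+\Omega_tF_{>J}+o_{L^2}(1), \tag{5.5}$$
where $F_{>J}=\sum_{j>J}\sqrt{\pi v_j}\,\varphi_jn_j^\dagger$. We have $\|F_{>J}\|^2=\pi\sum_{j>J}v_j$. Adding (5.5) to its adjoint proves (1.5).

Now let $U_0\in H^k$. By (3.1), the norms $\|L_{U(t)}^m\Pi U(t)\|$ with $m\le k$ are conserved. Induction with (2.1) bounds $U(t)$ in $H^k$ uniformly in $t$.

By (2.1) again, $\Omega_t$ and $Ge^{itD^2}W_\pm$ are uniformly bounded in the $H^m$ norms for $m\le k+1$. Interpolation upgrades to $H^k$ the convergence in Lemma 7. It does the same for $\Omega_tf-Ge^{itD^2}W_\pm f\to0$ when $f\in\mathcal H_{ac}\cap H^{k+1}$, and spectral truncation extends this to $f\in\mathcal H_{ac}\cap H^k$.

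So the error in (5.5) is $o(1)$ in $H^k$. Finally, $\|\Omega_tF_{>J}\|_{H^k}\le C\|F_{>J}\|$, because $L$ is bounded on its negative spectral subspace. This proves Theorem 3. ∎

## 6. Proof of Theorem 1

### Part (a)

Fix a point $a$ and a line $\ell$ with orthogonal projection $\mathsf p$. Put $\zeta=z-a$ and $Z=1-\mathsf p+\mathsf p/\zeta$. The substitution $\Theta=Z\tilde\Theta$ turns $\Theta'=iU\Theta$ into $\tilde\Theta'=Y\tilde\Theta$. In block form on $\ell\oplus\ell^\perp$, the coefficients are related by
$$iU=\begin{pmatrix}-1/\zeta+Y_{11}&Y_{12}/\zeta\\ \zeta Y_{21}&Y_{22}\end{pmatrix}.$$
So $Y$ is holomorphic at $a$ exactly when $U=iP/\zeta+B_0+O(\zeta)$, with $P$ an idempotent of range $\ell$ and $B_0\ell\subset\ell$. The constraint on a pole datum at $a_j$ is therefore equivalent to
$$\Theta=Z\tilde\Theta,\quad\text{with }\tilde\Theta\text{ holomorphic and invertible at }a_j. \tag{6.1}$$

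*Pole data lie in $\mathcal M_N$.* Solve $\Theta'=iU\Theta$ with $\Theta(0)=1$. The solution is unitary on $\mathbb R$. By (6.1) it continues meromorphically to the lower half-plane, with holomorphic inverse. The reflection $\Theta(z)=(\Theta(\bar z)^\dagger)^{-1}$ continues it holomorphically to the upper half-plane. There the zeros of $\det\Theta$ are the $\bar a_j$, and they are simple.

On $\mathbb R$ we have $U=O(1/z)$, so $\Theta$ grows at most polynomially and is rational. Being unitary on $\mathbb R$, it is regular at infinity.

On $\mathbb T$ we have $\Theta(z+2\pi)=\Theta(z)C_0$ with $C_0$ unitary. As $\operatorname{Im}z\to+\infty$,
$$U\to A:=\tfrac12\sum_j(P_j-P_j^\dagger),\qquad\Theta(z)C_0\Theta(z)^{-1}\to e^{2\pi iA}.$$
The limit is positive definite and has the same eigenvalues as $C_0$. Hence $C_0=1$ and $A=0$. The equation $d\Theta/dq=q^{-1}U\Theta$ is then regular at $q=0$. So $U\in\mathcal M_N$ in both cases.

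*Converse.* Let $U\in\mathcal M_N$ have distinct poles. At $a_j$, the function $\Theta^{-1}$ is holomorphic and its determinant has a simple zero. So $\ell_j=\ker\Theta^{-1}(a_j)$ is a line, and $\Theta^{-1}Z$ is holomorphic and invertible at $a_j$. This is (6.1).

By reflection, $U$ differs from the sum (1.2) by a constant. On $\mathbb R$ this constant is zero, because both functions vanish at infinity. On $\mathbb T$, $U$ vanishes at $\pm i\infty$ while the sum tends to $\pm A$, so the constant is again zero.

*Existence and uniqueness.* Let $\beta_k$ be the scalar Blaschke factor with pole $a_k$. Set $\Theta_0=1$ and
$$\Theta_k=\Theta_{k-1}(1-\mathsf p_k+\beta_k\mathsf p_k),$$
where $\mathsf p_k$ projects orthogonally onto $\Theta_{k-1}(a_k)^{-1}\ell_k$. Then $\ker\Theta_N^{-1}(a_j)=\ell_j$ for all $j$, which proves existence.

If $\Theta$ has the same poles and lines, then (6.1) and reflection show that $\Theta_N^{-1}\Theta$ is holomorphic on the whole $q$-sphere. It is therefore constant, which proves uniqueness.

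### Part (c)

*1 ⇒ 2.* For $h\in H^1_+$ we have $L(\Theta h)=\Theta Dh$. So $\Theta\mathcal H$ reduces $L$, and there $L$ is unitarily equivalent to $D$.

By the Toeplitz index theorem, $\mathcal K=\mathcal H\ominus\Theta\mathcal H$ has dimension $N$. It is invariant under $S_\eta^*$, so it lies in $\mathcal X$. By (4.2), the eigenvalues of $L$ on $\mathcal K$ are negative.

For $h\in\mathcal H$,
$$F^*(\Theta h)=\int U_0\Theta h=-i\int\Theta'h=0,$$
since $\Theta'$ and $h$ both lie in the Hardy space. Thus $F_{ac}=0$, and (4.5) gives 2.

*2 ⇒ 3.* By (4.5), the columns of $F$ lie in $\mathcal K=\operatorname{span}(\varphi_j)$. By (4.1), $X\mathcal K\subset\mathcal K$.

Let $\Phi$ have columns $-i\sqrt{\pi v_j}\,\varphi_j$. Then (4.2), (4.3) and (4.5) say that
$$X\Phi=\Phi M,\qquad I\Phi=-2\pi i\,\mathbf n,\qquad F=i\Phi\mathbf n^\dagger. \tag{6.2}$$
By (2.3), $\Phi=\mathbf nR$ with $R=(x-M)^{-1}$.

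Every admissible family satisfies
$$M-M^\dagger=-2iV^{-1},\qquad[V,M]=2i(1-\mathbf n^\dagger\mathbf n),\qquad VM-M^\dagger V=-2i\,\mathbf n^\dagger\mathbf n. \tag{6.3}$$
The first identity gives $U_0=i\mathbf n(R-R^\dagger)\mathbf n^\dagger=2\mathbf nRV^{-1}R^\dagger\mathbf n^\dagger$, which is 3.

*3 ⇒ 1.* By the first identity in (6.3), the eigenvalues of $M$ lie in the strip $1/\max v_k\le-\operatorname{Im}z\le1/\min v_k$. Put
$$\Theta=1-2i\,\mathbf nRV^{-1}\mathbf n^\dagger.$$
The third identity gives $V^{-1}\mathbf n^\dagger\Theta^\dagger=(x-M)V^{-1}R^\dagger\mathbf n^\dagger$ for real $x$. Hence $\Theta\Theta^\dagger=1$ and $-i\Theta'\Theta^\dagger=U_0$. It also gives
$$\det\Theta=\det(1-2iRV^{-1}\mathbf n^\dagger\mathbf n)=\frac{\det(x-M^\dagger)}{\det(x-M)}.$$
So $U_0\in\mathcal M_N$, and its poles are the eigenvalues of $M$.

*The evolution.* For any admissible family, $\Phi=\mathbf nR$ satisfies (6.2). The last two identities in (6.3) give
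$$U_0\Phi=i\mathbf nR^2+\tfrac12\mathbf n(R-R^\dagger)V.$$
Since $D\Phi=i\mathbf nR^2$, we get $L\Phi=-\frac12\Phi V$. Therefore $(X-2tL-z)\Phi=\Phi(M+tV-z)$, and (3.3) yields
$$\Pi U(t,z)=i(\Omega_t\Phi)(z)\,\mathbf n^\dagger=i\,\mathbf n(z-M-tV)^{-1}\mathbf n^\dagger.$$
Replacing $M$ by $M+tV$ amounts to replacing $x_j$ by $x_j+v_jt$. This proves (1.4), the bounds on the poles, and part (b) on the line.

### Part (b) on the circle

By [G1], the solution is global, smooth and bounded in $L^2$. Equation (1.1) is the compatibility condition of
$$\Theta_x=iU\Theta,\qquad\Theta_t=i(|D|U-U^2)\Theta.$$
So the initial $\Theta$ extends to a smooth, periodic, unitary solution of this system. Combining the two equations gives
$$\Theta_t=i\Theta_{xx}+b\,\Theta,\qquad b=2\partial_x\Pi U. \tag{6.4}$$
The coefficient $b$ has only positive frequencies. Hence $\Theta_-=(1-\Pi)\Theta$ solves
$$\partial_t\Theta_-=i\partial_x^2\Theta_-+(1-\Pi)(b\,\Theta_-),\qquad\Theta_-|_{t=0}=0.$$
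Gronwall's inequality in $L^2$ gives $\Theta_-=0$.

Thus $\Theta(t)$ is holomorphic in $|q|<1$, continuous up to the boundary and unitary there. By reflection it is rational. The winding number of its determinant is continuous in $t$, so it stays equal to $N$.

Taking the mean in (6.4) shows that $\Theta|_{q=0}$ is conserved. Hence $U(t)\in\mathcal M_N$, and $\sum_j\operatorname{Im}a_j=\log|\det\Theta|_{q=0}|$ is constant. This gives the lower bound on $\operatorname{Im}a_j$.

Each term in (1.3) is a positive Poisson kernel whose $L^2$ norm tends to infinity as $\operatorname{Im}a_j\to0$. Since $\|\operatorname{tr}U(t)\|$ is bounded, the upper bound follows. ∎
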